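\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Qb{\overline{\mathbb{Q}}}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\e{\varepsilon}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\Li{\mathrm{Li}}
\def\Cor{\mathrm{Cor}}
\def\St{\mathrm{St}}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\ord{\mathrm{ord}}
\def\sgn{\mathrm{sgn}}
\def\spc{\mathrm{sp}}

\begin{document}

\title[functional equations of the tetralogarithm]{a finite basis for the functional equations of the tetralogarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

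\begin{abstract}
We construct finitely many functional equations of the tetralogarithm, with rational functions over $\Q$ as arguments, that do for it what the 5-term relation does for the dilogarithm. They imply every functional equation with arguments in $\Qb(t)$, and every linear relation among motivic tetralogarithms over a number field. For rational arguments in any number of variables, over any subfield of $\C$, the only further equations needed are those that Gangl's formula attaches to relations among 5-term relations. These are superfluous if the weight two part of $K_4$ vanishes, and a weak form of that vanishing is necessary for a finite basis to exist.
\end{abstract}

\subjclass[2020]{Primary: 11G55; secondary: 19F27}

\keywords{Bloch group, tetralogarithm, functional equation, 5-term relation}

\maketitle

\section{Introduction}

The single-valued tetralogarithm of \cite{Zag91} is the continuous function on $\P^1(\C)$ given by
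\begin{equation*}
\cL_4(z)=\mathrm{Im}\sum_{j=0}^{3}\frac{2^jB_j}{j!}\log^j|z|\,\Li_{4-j}(z)\,,
\end{equation*}
with $B_j$ the Bernoulli numbers. It is the weight four analogue of the Bloch-Wigner dilogarithm $D$. Every functional equation of $D$ with rational functions as arguments comes from the 5-term relation. This is due to Wojtkowiak for one variable (see \cite[Proposition~4]{Zag07}), and de Jeu \cite{dJ} deduced a sharp version for any number of variables from work of Suslin \cite{Sus}.

One would like to have a similar finite set of equations in each weight. Lacking it, Goncharov defined his higher Bloch groups in \cite{Gon95} by imposing all functional equations in one variable at once. In weight three he found a 22-term relation, and the group it defines was recently related to the $K$-theory of any field by Kupers, Rudenko and Sierra \cite{KRS1}. In weight four, Gangl \cite{Gan} showed that a certain double polylogarithm satisfies the 5-term relation modulo tetralogarithms, and obtained a functional equation with 931 terms. Goncharov and Rudenko \cite{GR} reproved Gangl's formula and observed that it turns each relation among 5-term relations into a functional equation. Rudenko \cite{Rud15} showed that any $\cL_4(f(t))$ can be rewritten using arguments of degree at most two. As far as we know, it has remained open whether finitely many equations of $\cL_4$ imply all the others, over any field of characteristic zero.

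We prove that they do for arguments in $\Qb(t)$ (Proposition~\ref{algprop}). In fact one equation suffices (Remark~\ref{singlerem}). The same finite set gives all relations among motivic tetralogarithms over a number field $k$, and hence a description of $K_7(k)\otimes\Q$ parallel to that of $K_3(k)\otimes\Q$ by the Bloch group (Proposition~\ref{nfprop}). For any number of variables and any subfield of $\C$ we describe all functional equations with rational arguments (Proposition~\ref{genprop}). The statements are in Section~\ref{results} and the proofs in Section~\ref{proofs}.

Our results fall short of a complete answer in three respects. In Proposition~\ref{genprop} the finite set is supplemented by Gangl's formula applied to relations among 5-term relations, and we can dispense with these only under a case of the Beilinson-Soul\'e conjecture. (Proposition~\ref{sharpprop} shows that some such hypothesis is unavoidable.) Our equations are produced by a finite procedure, but we do not write them out. And we say nothing about arbitrary algebraic arguments, which already for $D$ is the open rigidity problem discussed in \cite{dJ}.

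The proof has two parts. Among multiple polylogarithms, the decomposition relation of \cite{KRS1} lets us lower the degree of the arguments, in the spirit of Wojtkowiak's argument. We then eliminate everything but tetralogarithms from the resulting derivation. For this to cost only finitely many equations, all degenerate cases included, we need a version of Gangl's formula without points of indeterminacy. We obtain it from the Klein group of four points on $\P^1$, a device also used in \cite{Rud15}.

\section{The results} \label{results}

All fields have characteristic zero, and all Abelian groups that occur as coefficients or as $K$-groups are tensored with $\Q$. For a field $F$ we let $\Q[F^*]$ be the vector space with basis $[x]$ for $x$ in $F\setminus\{0\}$, and we put $[0]=[\infty]=0$.

Let $k$ be a subfield of $\C$. We call $\a=\sum_jc_j[f_j]$ in $\Q[k(t_1,\dots,t_n)^*]$ a \emph{functional equation} if $\cL_4(\a)=\sum_jc_j\cL_4(f_j)$ is constant. By giving $t_n,\dots,t_1$ values in $k$, one after the other, we obtain an element of $\Q[k^*]$, which we call a \emph{complete specialisation} of $\a$.

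We must say what it means to follow from an equation $\e$ in $\Q[\Q(x_1,\dots,x_m)^*]$. Let $Y$ be any smooth variety over $\Q$ with function field $\Q(x_1,\dots,x_m)$ on which all arguments of $\e$ are morphisms to $\P^1$. For $Q$ in $Y(F)$ we call $\e(Q)$ in $\Q[F^*]$ an \emph{instance} of $\e$. So the instances are the results of substituting elements of $F$ for the $x_i$, together with their degenerations. In Section~\ref{proofs} we construct a finite set $\cE$ of such $\e$, with $m\le10$ and $\cL_4(\e)=0$. It is the same set for all fields, and we put
\begin{equation*}
R_4(F)=\langle\text{instances in $\Q[F^*]$ of the elements of $\cE$}\rangle\,.
\end{equation*}

\begin{proposition} \label{algprop}
Let $\a$ be in $\Q[\Qb(t)^*]$ and $b$ in $\Qb$. Then $\cL_4(\a)$ is constant if and only if $\a-\a(b)$ is in $R_4(\Qb(t))$.
\end{proposition}

\begin{remark} \label{singlerem}
Here $\cE$ can be replaced with a single equation, the sum of its elements written in disjoint sets of variables. Indeed, if $\a-\a(b)$ is a combination of instances $\e(Q(t))$, then by subtracting the value at $b$ we see it is a combination of the $\e(Q(t))-\e(Q(b))$. Each of those is a difference of two instances of the sum.
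\end{remark}

The next result concerns values instead of functions. We write $B_3(k)$ for Goncharov's group, defined by the 22-term relation.

\begin{proposition} \label{nfprop}
Let $k$ be a number field. Then $R_4(k)$ is the kernel of the map that sends $[x]$ to the motivic tetralogarithm of $x$ in the Lie coalgebra of mixed Tate motives over $k$. Moreover,
\begin{equation*}
K_7(k)\simeq\ker\bigl(\Q[k^*]/R_4(k)\to B_3(k)\otimes k^*\bigr)\,,
\end{equation*}
where $[x]$ is mapped to $\{x\}_3\otimes x$.
\end{proposition}

For general fields we need relations among 5-term relations. Let $C_m(F)$ be spanned by the $m$-tuples of distinct points of $\P^1(F)$, modulo $\PGL_2(F)$, with permutations acting by their sign. Omitting points gives the usual differential $d$, and a complex
\begin{equation*}
C_6(F)\to C_5(F)\to C_4(F)\,.
\end{equation*}
We write $(z)$ for $(\infty,0,1,z)$, and read a tuple with a repeated point as $0$. The image of $C_5(F)$ is spanned by the 5-term relations, and we denote its cokernel by $B_2(F)$. Let $Z(F)$ be the kernel of $d$ on $C_5(F)$.

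In Section~\ref{proofs} we define a linear map
\begin{equation*}
\Sigma:C_5(F)\otimes C_4(F)\to\Q[F^*]\,.
\end{equation*}
It is given on all generators by one formula over $\Q$, and is our version of Gangl's formula. The function $\cL_4$ vanishes on the image of $Z(\C)\otimes C_4(\C)$. We write $K_4^{(2)}$ for the part of $K_4$ of weight two for the Adams operations.

\begin{proposition} \label{genprop}
Let $k$ be a subfield of $\C$, let $K$ be an algebraic closure of $k(t_1,\dots,t_{n-1})$, and put $\Omega=K(t_n)$. If $\a$ in $\Q[k(t_1,\dots,t_n)^*]$ is a functional equation, and $\a'$ is a complete specialisation of it, then $\a-\a'$ is in
\begin{equation*}
R_4(\Omega)+\Sigma\bigl(Z(\Omega)\otimes C_4(\Omega)\bigr)\,.
\end{equation*}
If $K_4^{(2)}(K)=0$, then $\a-\a'$ is in $R_4(\Omega)$.
\end{proposition}

The Beilinson-Soul\'e conjecture predicts that $K_4^{(2)}$ of every field is zero. By Lemma~\ref{Klemma} this means that $Z(F)$ is spanned by the boundaries $dh$ of 6-tuples, which have six terms. Our last result says that any finite basis forces a statement of this kind.

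\begin{proposition} \label{sharpprop}
Let $k$ be an algebraically closed subfield of $\C$. Suppose there are finitely many functional equations over $\Q$ whose instances, together with $\Q[k^*]$, span all functional equations in $\Q[k(t)^*]$. Then for some $N$ the space $Z(k)$ is spanned by elements with at most $N$ terms.
\end{proposition}

\section{The proofs} \label{proofs}

We first collect the results from the literature that we use. Let $\cH$ be the graded Lie coalgebra of framed $\Q$-Hodge-Tate structures. Complex numbers $x_0,\dots,x_4$, not all equal, define a correlator $\Cor(x_0,\dots,x_4)$ in $\cH_4$ (see \cite{Gon19}, and \cite[\S2]{MR} for a summary). It is invariant under affine transformations and cyclic permutations, and it satisfies the shuffle relations in $x_1,\dots,x_4$. In particular, reversing the order changes its sign. We put $\Li(a)=-\Cor(1,0,0,0,a)$. There is a linear map $\cH_4\to\R$ that takes $\Li(a)$ to $\cL_4(a)$ \cite{BD}.

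The space $\cG_4(F)$ of \cite[Theorem~C.a]{KRS1} is generated by the 5-tuples $x$ in $F$ with entries not all equal. The relations are invariance under translations and cyclic permutations, the shuffle relations, and the decomposition relations
\begin{equation} \label{dec}
\Cor(x)-\Cor(y)=\sum\pm\,\Cor\Bigl(0,\frac{x_{i_1}-x_{j_1}}{y_{i_1}-y_{j_1}},\dots,\frac{x_{i_4}-x_{j_4}}{y_{i_4}-y_{j_4}}\Bigr)\,.
\end{equation}
The sum is a fixed finite one, the $(i_l,j_l)$ are the edges of a tree on $\{0,\dots,4\}$, and terms with a zero denominator are left out. The signs and the trees will not matter. These relations hold in $\cH_4$, by the Hodge realisation of loc.~cit.

The double polylogarithm that we use is $L(x,y)=\Cor(0,0,x,1,y)=-L(y,x)$. With $S_3$ permuting $0$, $1$ and $\infty$, we define $I$ on $\wedge^2C_4(\C)$ by
\begin{equation*}
I((x)\wedge(y))=\frac1{36}\sum_{\sigma,\tau\in S_3}\sgn(\sigma\tau)\,L(\sigma x,\tau y)\,.
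\end{equation*}
The component in $\wedge^2\cH_2$ of its cobracket is, up to a fixed sign, the wedge product of the dilogarithms of $x$ and $y$. For $\Li(a)$ this component is zero.

\begin{definition}
An \emph{expression} over $F$ is a formal sum of an element of $\Q[F^*]$, an element of $\wedge^2C_4(F)$, and a combination of 5-tuples as above, taken modulo affine transformations. Over $\C$ it has a value in $\cH_4$, obtained by applying $\Li$, $I$ and $\Cor$. An expression over a finitely generated field is \emph{true} if its value is zero under every complex embedding.
\end{definition}

If $F$ has a discrete valuation that is trivial on $\Q$, then we specialise expressions to the residue field as follows. We map $[f]$ to $[\bar f]$. A 5-tuple is moved by an affine transformation until it is integral with non-constant reduction, and is then reduced. We map $(x)\wedge(y)$ to $(\bar x)\wedge(\bar y)$, unless both $\bar x$ and $\bar y$ are in $\{0,1,\infty\}$. In that case we may assume $\bar x=\bar y=\infty$, and with $\rho$ the reduction of $y/x$ we put
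\begin{equation*}
\spc((x)\wedge(y))=\tfrac1{12}\bigl([-\rho]-[\rho]-[-\rho^{-1}]+[\rho^{-1}]\bigr)\,.
\end{equation*}
These rules agree with specialising the 36 correlators in $I$, because $\Li(\rho^{-1})=-\Li(\rho)$ and $\Cor(0,0,1,0,\rho)=-3\,\Li(\rho)$. We use two standard facts on unipotent variations of mixed Hodge structure (see \cite{HZ} and \cite{Gon02}).

\begin{itemize}
\item[(a)] A specialisation of a true expression is true. In particular, so is every instance of a true element of $\Q[\Q(x_1,\dots,x_m)^*]$.

\item[(b)] Let $k\subseteq\C$ be algebraically closed, and let $\mathrm{Div}^0$ be the space of divisors of degree zero on $\P^1(k)$. An expression $e$ over $k(t)$ has a \emph{word} $w(e)$ in $(\mathrm{Div}^0)^{\otimes4}$ modulo shuffles, namely its symbol modulo constants. The difference of its values at two points is the iterated integral of $w(e)$ between them, and its value is constant if and only if $w(e)=0$. The word of $\Cor(a_1,\dots,a_4,t)$ is $\bigotimes_i([a_i]-[\infty])$. The word of $[f]$ is $-v\otimes u\otimes u\otimes u$, with $u$ and $v$ the divisors of $f$ and $1-f$.
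\end{itemize}

\noindent
The map $u^3\otimes v\mapsto v\otimes u\otimes u\otimes u$ embeds the Schur functor $(\mathrm{Sym}^3\otimes\mathrm{id})/\mathrm{Sym}^4$ into words modulo shuffles. So Zagier's criterion, in the sharpened form given in \cite[\S1]{Rud15}, reads as follows.

\begin{itemize}
\item[(c)] An element $\a$ of $\Q[k(t)^*]$ is a functional equation if and only if $w(\a)=0$.
\end{itemize}

We shall control degenerations by working on the complement $X$ of finitely many hyperplanes defined over $\Q$. We call an expression over $\Q(X)$ \emph{tame on $X$} if the following are units on $X$: each $f$ in a term $[f]$; each $g$ and $1-g$ in a factor $(g)$; and each non-zero difference of entries of a 5-tuple. Such an expression $e$ has an evaluation $e(P)$ at every point $P$ of $X$.

Here is the form of Gangl's theorem that we need.

\begin{lemma} \label{kleinlemma}
\textup{(1)} The difference $L(x,y)-I((x)\wedge(y))$ is a combination of terms $\Li(g)$ with $g$ a unit on $(\P^1\setminus\{0,1,\infty\})^2$.

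\textup{(2)} Let $X$ consist of the $(p_1,p_2,p_3,y)$ with $0,p_1,p_2,p_3$ distinct and $y\ne0,p_1,p_2$. There is a $\kappa(p_1,p_2,p_3,y)$ in $\Q[\Q(X)^*]$, with arguments that are homogeneous of degree zero, such that
\begin{equation} \label{klein}
d(\infty,0,p_1,p_2,p_3)\wedge\bigl((y/p_1)+(y/p_2)\bigr)-\kappa(p_1,p_2,p_3,y)
\end{equation}
is true and tame on $X$.
\end{lemma}

\begin{proof}
Extend $\Cor$ multilinearly to divisors of degree zero, ignoring $[\infty]$, and put $G_u(v,v')=\Cor(v,u,u,u,v')$. This is cubic in $u$, and bilinear and alternating in $v$ and $v'$. It is the iterated integral of $v\otimes u\otimes u\otimes u$ over a chain with boundary $v'$, so it is invariant under $\PGL_2$. Also, $G_u(u,v')=0$ by the shuffle relations. If $u$ is the divisor of $f$, and $c\ne0,\infty$, then (b) gives
\begin{equation} \label{pull}
G_u\bigl(f^*([c]-[\infty]),[t]-[t']\bigr)=\Li(f(t')/c)-\Li(f(t)/c)\,.
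\end{equation}
So if $v$ is a pull-back under $f$, then $G_u(v,v')$ is a combination of the $\Li(f(p')/f(p))$ for $p$ in the support of $v$ and $p'$ in that of $v'$. We write $\equiv$ for equality modulo combinations of $\Li(g)$ with $g$ a unit on the variety in the statement. In each use of \eqref{pull} below, every $f(p')/f(p)$ that contributes is such a unit.

(1) Let $T=\{0,1,\infty\}$. For $u$ supported on $T$, let $u_T$ be the product of its three coefficients. Take $v$ and $v'$ supported on $T$ and the $S_3$-orbits of $x$ and $y$. If $u_T=0$, then $u$ is a multiple of the divisor of a function of degree one, so $G_u(v,v')\equiv0$. A cubic form on a plane that vanishes on three lines is determined up to a factor, hence
\begin{equation*}
G_u(v,v')\equiv u_T\,\Gamma(v,v')\,.
\end{equation*}
Here $\Gamma$ is, modulo $\equiv$, bilinear, alternating and invariant under $S_3$. From $G_u(u,v')=0$ we see that it vanishes if $v$ is supported on $T$. So it only depends on the parts of $v$ and $v'$ outside $T$, and we may write $\Gamma(x,y)$. Take $u=\lambda[0]+\mu[1]-(\lambda+\mu)[\infty]$ and compare the coefficients of $\lambda^2\mu$. This gives
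\begin{equation*}
-\Gamma(x,y)\equiv\Cor(x,0,0,1,y)+\Cor(x,0,1,0,y)+\Cor(x,1,0,0,y)=L(x,y)\,,
\end{equation*}
where the last step follows from the shuffle relations. Using \eqref{pull} for $f(z)=z(1-z)$, for which $u_T=-2$, we find $\Gamma(x,y)+\Gamma(1-x,y)\equiv0$. By the invariance under $S_3$ the same holds for the other transpositions, and by antisymmetry also in the second variable. This proves (1).

(2) We may take $p_1=1$. Let $A=(a_0,a_1,a_2,a_3)=(p_2,\infty,0,1)$ and $b=p_3$. Let $V$ be the Klein four-group in $\PGL_2$ that permutes $A$ by double transpositions. The triples in $A$ are the $\g T$ for $\g$ in $V$, where now $T=(a_1,a_2,a_3)$ is ordered. For $u$ supported on $A$, and $v$, $v'$ supported on $A\cup Vb\cup Vy$, we have
\begin{equation*}
G_u(v,v')\equiv-\sum_{\g\in V}u_{\g T}\,I\bigl((\g T,v)\wedge(\g T,v')\bigr)\,.
\end{equation*}
Indeed, by the proof of (1) this holds on each of the four planes where a coefficient of $u$ is zero, and both sides are cubic in $u$.

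Let $\chi$ be a non-trivial character of $V$, and take
\begin{equation*}
u=\sum_\g\chi(\g)[\g a_0]\,,\qquad v=\sum_\g\bigl([\g b]-[\g a_0]\bigr)\,,\qquad v'=\sum_\g\chi(\g)[\g y]\,.
\end{equation*}
Then $u$ is the divisor of a quotient map $f$ for $\ker(\chi)$, and $v$ is a pull-back under $f$. So the left-hand side is $\equiv0$. On the right we have $u_{\g T}=\chi(\g)$, $(\g T,v')=\chi(\g)(T,v')$, and
\begin{equation*}
(\g T,v)=(T,v)=\sum_{\g'\in V}(\g'T,b)+(A)=d(A,b)\,.
\end{equation*}
Hence $I(d(A,b)\wedge(T,v'))\equiv0$. The three divisors $v'$ span the combinations of the $[\g y]$ of degree zero, so this also holds for $v'=[p_2/y]-[y]$. For that divisor $(T,v')=-(y/p_2)-(y/p_1)$.
\end{proof}

Each argument of $\kappa$ is a constant times a monomial in the linear forms that define $X$. At most one of those vanishes if we allow $y=p_1$ or $y=p_2$. So the arguments are morphisms to $\P^1$ for all $y\ne0,\infty$, and the restrictions of \eqref{klein} to these two hyperplanes are again true and tame.

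Put $r=(\infty,0,p_1,p_2,p_3)$. By combining three copies of \eqref{klein} we see that $I(dr\wedge(y/p_1))$ is the value of
\begin{equation*}
\tfrac12\bigl(\kappa(p_1,p_2,p_3,y)-\kappa(p_1,p_3,p_2,y)-\kappa(p_2,p_3,p_1,y)\bigr)\,.
\end{equation*}
We view this as a function of an ordered 5-tuple $r$ and an ordered 4-tuple $c=(y/p_1)$, and define $\Sigma(r\otimes c)$ as its signed average over $S_5\times S_4$. Write $\partial(r\otimes c)=dr\wedge c$. Then, for each $\eta$ in $C_5(F)\otimes C_4(F)$,
\begin{equation} \label{gangl}
\partial\eta-\Sigma(\eta)
\end{equation}
is a combination of evaluations of \eqref{klein} and its two restrictions. In particular it is true.

\begin{lemma} \label{tamelemma}
Let $e$ be true and tame on $X$. Then there are finitely many true expressions $e_j$, tame on hyperplane complements $X_j$ with $\dim X_j\le\dim X+1$, with the following property. For every discretely valued field $F$ and $P$ in $X(F)$, we have $\spc(e(P))=e_j(Q)$ for some $j$ and some point $Q$ of $X_j$ over the residue field.
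\end{lemma}

\begin{proof}
After homogenising, $X$ is defined by linear forms $\ell_1,\dots,\ell_N$, which we may assume to span the $\Q$-vector space $W$ of all linear forms. Let $n_i$ be the valuation of $\ell_i(P)$, and filter $W$ by the spans $W_{\ge n}$ of the $\ell_i$ with $n_i\ge n$. Then $\ell_i$ is not in $W_{\ge n_i+1}$, so it has a non-zero image $\bar\ell_i$ in $\mathrm{gr}_{n_i}W$. Let $X'$ be the complement of the hyperplanes $\bar\ell_i=0$ in the dual of $\mathrm{gr}\,W$. Leading coefficients with respect to a uniformiser turn $P$ into a point $Q$ of $X'$.

A unit $c\prod\ell_i^{m_i}$ has valuation $\sum m_in_i$ at $P$, and leading coefficient $c\prod\bar\ell_i(Q)^{m_i}$. Therefore $\spc(e(P))=e'(Q)$ for an $e'$ that is tame on $X'$. The pair $(X',e')$ depends only on the signs of finitely many linear forms in the $n_i$, so there are finitely many such pairs. Finally, split the filtration, and multiply the part of degree $n$ by $s^n$ for a variable $s$. This gives a generic point of $X$ over $\Q(X')(s)$ at which $e$ specialises to $e'$. So $e'$ is true by~(a).
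\end{proof}

We now construct $\cE$, by enlarging it finitely many times with true elements. At each stage we put
\begin{equation*}
E(F)=\frac{\Q[F^*]\oplus\wedge^2C_4(F)}{R_4(F)+\langle\partial\eta-\Sigma(\eta)\text{ with $\eta$ in $C_5(F)\otimes C_4(F)$}\rangle}\,.
\end{equation*}
All relations in it are true. We start with the two equations in four variables
\begin{equation} \label{first}
\Sigma(dh\otimes c)\qquad\text{and}\qquad\Sigma(r\otimes dr'+r'\otimes dr)\,,
\end{equation}
for generic $h$ in $C_6$, $c$ in $C_4$, and $r$, $r'$ in $C_5$. They are true by \eqref{gangl}. (They are the analogues for our $\Sigma$ of the equations considered in \cite{GR} and \cite{Gan}.) Because the arguments of $\Sigma$ are morphisms, $R_4(F)$ contains \eqref{first} for all $h$, $c$, $r$ and $r'$ over $F$.

\begin{lemma} \label{splemma}
We can enlarge $\cE$ so that specialisation is well-defined on $E(F)$ for every discretely valued $F$. This remains so under further enlargement.
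\end{lemma}

\begin{proof}
By resolution of singularities we may take $Y$ projective in the definition of an instance. So instances specialise to instances.

It remains to treat \eqref{gangl}. Apply Lemma~\ref{tamelemma} to \eqref{klein} and its two restrictions. A 5-tuple $r$ of points of $\P^1$ either has distinct reductions in a suitable coordinate, and then $dr$ reduces to $d\bar r$, or it does not, and then $dr$ reduces to $0$ in $C_4$. So each $e_j$ has the form $\partial\eta_j-\b_j$, with $\b_j$ in $\Q[\Q(X_j)^*]$, and with the points of each tuple in $\eta_j$ distinct on all of $X_j$. We add the true elements $\Sigma(\eta_j)-\b_j$ to $\cE$. Their arguments are morphisms on $X_j$, so each $e_j(Q)$ is now zero in $E$. The specialisation of \eqref{gangl} is a combination of such $e_j(Q)$.
\end{proof}

\begin{lemma} \label{addlemma}
Let $F=\Q(x_1,\dots,x_m)$, and let $e$ in $\Q[F^*]\oplus\wedge^2C_4(F)$ be true. Then $e$ is zero in $E(F)$ after we add one element to $\cE$. If $e$ is tame on $X$, then so are all its evaluations at points of $X$, over any field.
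\end{lemma}

\begin{proof}
Write $e=\b+\omega$. The cobracket shows that $\omega$ maps to zero in $\wedge^2(\wedge^2F^*)$ under $(x)\mapsto x\wedge(1-x)$. The map $B_2(F)\to\wedge^2F^*$ is injective, because its kernel is $K_3^{\mathrm{ind}}(F)=K_3^{\mathrm{ind}}(\Q)=0$ (see \cite{Sus} or \cite[\S3]{dJ}). So $\omega=\partial\eta$ for some $\eta$, and we add $\b+\Sigma(\eta)$. For the last statement, extend scalars and specialise the coordinates one at a time, using Lemma~\ref{splemma}.
\end{proof}

\begin{lemma} \label{thetalemma}
We can enlarge $\cE$ so that there is a linear map $\theta:\cG_4(F)\to E(F)$, natural in $F$, with $\theta(1,0,0,0,a)=-[a]$ for all $a\ne0$. It is invariant under affine transformations of 5-tuples, and $\Cor(x)-\theta(x)$ is true for each $x$.
\end{lemma}

\begin{proof}
We first recall the reduction to depth two. The quadrangular polylogarithm of weight four of $x_0,\dots,x_5$ is a signed sum of correlators $\Cor(x_{i_0},\dots,x_{i_4})$ with $i_0\le\dots\le i_4$, and $\Cor(x_0,\dots,x_4)$ is one of them \cite[\S3.2]{MR}. By \cite[Theorem~1.2]{Rud23} it is a combination of terms $L(g,h)$ with $g$ and $h$ cross-ratios of the $x_i$, and of $\Li$ of products of cross-ratios. By Lemma~\ref{kleinlemma}(1) we may replace $L$ with $I$. Take the alternating sum over all ways of sending some of $x_0,\dots,x_4$ to $\infty$, and put $x_5=\infty$. Of the correlators only $\Cor(x_0,\dots,x_4)$ survives. So we have a true expression $\Cor(x)-\theta(x)$, with $\theta(x)$ in $\Q[F^*]\oplus\wedge^2C_4(F)$, that is affine invariant and tame on the space of 5-tuples with distinct entries. By letting entries coincide, one at a time, we get such an expression for each of the finitely many patterns of equalities among the $x_i$. We fix one for each pattern. This defines $\theta(x)$ for all $x$ over all fields.

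Next we make $\theta$ commute with specialisation. Apply Lemma~\ref{tamelemma} to each of these expressions. Each resulting $e_j$ is of the form $\Cor(x^{(j)})-e_j'$, and by tameness the pattern of $x^{(j)}$ is constant on $X_j$. So $\theta(x^{(j)})-e_j'$ is true and tame on $X_j$, and we apply Lemma~\ref{addlemma} to it. After this we have $\spc(\theta(x))=\theta(\spc(x))$ in $E$ for all $x$.

Finally, we apply Lemma~\ref{addlemma} to the images under $\theta$ of the following true expressions:
\begin{itemize}
\item the cyclic and shuffle relations, for generic $x$;
\item the relation \eqref{dec}, for generic $x$ and for generic $y$ of each pattern;
\item $\Cor(1,0,0,0,a)+[a]$, for generic $a$.
\end{itemize}
Every other case of these relations is obtained by extending scalars and specialising one variable at a time. No 5-tuple becomes constant in this process; for the right-hand side of \eqref{dec} this is because the edges form a tree. So all the relations hold in $E(F)$.
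\end{proof}

This completes the construction of $\cE$. The largest number of variables used is ten, in \eqref{dec}. We now determine what is lost in passing from $\Q[F^*]$ to $E(F)$.

\begin{lemma} \label{kerlemma}
The kernel of $\Q[F^*]\to E(F)$ is $R_4(F)+\Sigma(Z(F)\otimes C_4(F))$. It equals $R_4(F)$ if $Z(F)=dC_6(F)$.
\end{lemma}

\begin{proof}
The kernel is $R_4(F)+\Sigma(\ker\partial)$. Put $U=dC_5(F)$. If $\partial\eta=0$, then the image of $\eta$ in $U\otimes C_4(F)$ is a symmetric tensor, so it is a symmetric element of $U\otimes U$. Hence $\ker\partial$ is spanned by $Z(F)\otimes C_4(F)$ and the $r\otimes dr'+r'\otimes dr$. Both statements now follow from \eqref{first}.
\end{proof}

The next lemma is read off from the rank spectral sequence as set up in \cite{KRS1} (cf.~Theorem~B there).

\begin{lemma} \label{Klemma}
There is a natural isomorphism $Z(F)/dC_6(F)\simeq K_4^{(2)}(F)$. This group is the same for $F$ and $F(t)$, and it is zero if $F$ is algebraic over $\Q$.
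\end{lemma}

\begin{proof}
The spectral sequence has $E^1_{n,q}=H_{q-2n+2}(\GL_n(F),\St_n^\infty)$, with $\St_n^\infty$ the infinite Steinberg module. Its differentials lower $q$ by one, and it converges to $K_q(F)$. We have $E^1_{1,q}=\wedge^qF^*$, and $E^1_{n,q}=0$ if $n\ge2$ and $q\le2n-2$ \cite{GKRW}. Duality of vector spaces acts on it, by $(-1)^q$ on $E^1_{1,q}$, by $(-1)^n$ on $E^1_{n,2n-1}=\cG_n(F)$ \cite[\S1.2]{KRS1}, and by $(-1)^j$ on $K_q^{(j)}(F)$.

The only terms that can interact with $E^1_{2,4}$ are $E^1_{3,5}$ and $E^1_{1,3}$, and duality acts on both by $-1$. So the invariant part of $E^1_{2,4}$ is the quotient of $K_4^{(2)}(F)\oplus K_4^{(4)}(F)$ by the image of $\wedge^4F^*$. That image is the Milnor part $K_4^{(4)}(F)$.

On the other hand, rational homology does not distinguish between $\GL_2(F)$ and $\PGL_2(F)\times F^*$. Duality is conjugate to $g\mapsto g/\det(g)$, which inverts $F^*$ and is the identity on $\PGL_2(F)$ and on $\P^1(F)$. So it acts on $\St_2^\infty$ by a sign, and the sign is $+1$ as it is so on $\cG_2(F)$. The module $\St_2^\infty$ is the exterior square of the divisors of degree zero on $\P^1(F)$. It has a resolution by the $\wedge^m\Q[\P^1(F)]$ with $m\ge3$, which are projective over $\PGL_2(F)$ because the stabilisers are finite. Their coinvariants are the $C_m(F)$, and $C_3(F)=0$. Hence the invariant part of $E^1_{2,4}$ is $H_2(\PGL_2(F),\St_2^\infty)=Z(F)/dC_6(F)$.

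The statement for $F(t)$ follows from the localisation sequence, since $K_3^{(1)}$ of a field is zero. The last statement is due to Borel \cite{Bor}.
\end{proof}

The last ingredient is the reduction of degrees.

\begin{lemma} \label{euclidlemma}
If $k$ is algebraically closed, then the image of $\theta$ in $E(k(t))$ is spanned by the $\theta(a_0,\dots,a_4)$ and the $\theta(a_1,\dots,a_4,t)$ with all $a_i$ in $k$.
\end{lemma}

\begin{proof}
By affine invariance we need only consider $x$ with entries in $k[t]$. Let $V_m$ be spanned by the $\theta(x)$ with all entries of degree at most $m$. For $m\ge1$, let $V_m'$ be spanned by those for which, moreover, $x_1,\dots,x_4$ have degree less than $m$. We show that $V_m=V_m'$ for $m\ge1$, and that $V_m'=V_{m-1}$ for $m\ge2$. Then the image of $\theta$ is $V_1'$, which gives the lemma.

Let $x$ have entries of degree at most $m$, and let $y_i$ be the coefficient of $t^m$ in $x_i$. If all $y_i$ are equal, then a translation shows that $\theta(x)$ is in $V_{m-1}$. If not, we use \eqref{dec}. All four quotients in each term are monic of degree $m$, so translating by $-t^m$ shows that the term is in $V_m'$. So is the constant $\theta(y)$.

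Now let $x_0$ have degree $m\ge2$, and let $x_1,\dots,x_4$ have smaller degree. Put $y_0=t$, and for $i\ge1$ let $y_i$ in $k$ be a root of $x_0-x_i$. Then every quotient in \eqref{dec} is a polynomial of degree less than $m$, and $\theta(y)$ is in $V_1$. So $\theta(x)$ is in $V_{m-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{genprop}.]
We first show that $\a-\a'$ is zero in $E(\Omega)$. For this we may assume that $k$ is finitely generated, so that $K$ embeds into $\C$ over $k$. Write $t$ for $t_n$. Then $\a$ is a functional equation over $K(t)$, and $w(\a)=0$ by (c).

By Lemmas~\ref{thetalemma} and~\ref{euclidlemma} we have
\begin{equation*}
\a=e_0+\sum_an_a\,\theta(a_1,\dots,a_4,t)
\end{equation*}
in $E(\Omega)$, with $e_0$ and the $a_i$ defined over $K$. The relations in $E(\Omega)$ are true, so by (b) both sides have the same word. The $[a]-[\infty]$ form a basis of $\mathrm{Div}^0$, hence $\sum_an_a(a_1,\dots,a_4)$ is a combination of shuffles. So the sum vanishes, and $\a=e_0$ in $E(\Omega)$. Specialising $t$ to $b$ in $k$ gives $\a|_{t=b}=e_0$ as well.

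Since $\cL_4$ is continuous on $\P^1(\C)$, the element $\a|_{t=b}$ is a functional equation in $n-1$ variables. By induction, $\a-\a'$ is zero in $E(\Omega)$. Both statements now follow from Lemmas~\ref{kerlemma} and~\ref{Klemma}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{algprop}.]
One implication is Proposition~\ref{genprop} for $n=1$ and $K=\Qb$, as $K_4(\Qb)=0$. The other holds because the elements of $R_4(\Qb(t))$ are true.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nfprop}.]
The Hodge realisations for the embeddings of $k$ are jointly injective on the motivic Lie coalgebra (see \cite[\S2]{DG}). So true expressions over $k$ vanish in it, and in particular $R_4(k)$ does.

Conversely, by the main theorem of \cite{KRS2} the motivic Lie coalgebra is $\cG(k)$. If $\a$ maps to zero in $\cG_4(k)$, then it is zero in $E(k)$ by Lemma~\ref{thetalemma}. So it is in $R_4(k)$ by Lemmas~\ref{kerlemma} and~\ref{Klemma}.

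The group $K_7(k)$ is the kernel of the cobracket on $\cG_4(k)$. By \cite[Theorem~C.c]{KRS1} this cobracket takes values in $(B_3(k)\otimes k^*)\oplus\wedge^2B_2(k)$. Using $\theta$, write an element of the kernel as $\Li(\b)+I(\omega)$. Then $\omega$ is zero in $\wedge^2B_2(k)$, so $\omega=\partial\eta$ for some $\eta$, and the element equals $\Li(\b+\Sigma(\eta))$. As the cobracket of $\Li(x)$ is $\pm\{x\}_3\otimes x$, this gives the formula for $K_7(k)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sharpprop}.]
We shall attach an element of $H=Z(k)/dC_6(k)$ to each functional equation over $k(t)$. We specialise a tuple in $C_m(k(t))$ to its reduction if its points stay distinct in a suitable coordinate, and to $0$ otherwise. This commutes with $d$.

For $\a=\sum_fc_f[f]$ in $\Q[k(t)^*]$, we define in $C_4(k(t))$ the elements
\begin{align*}
\b(\a)&=\sum_fc_f\,\ord_0(f)\,\ord_\infty(f)\,(f)\,,\\
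\rho(\a)&=\sum_fc_f\,\ord_0(f)\,\ord_\infty(f)\sum_{a,b\in k}\ord_a(f)\,\ord_b(1-f)\,(\infty,a,b,t)\,.
\end{align*}
The first specialises to zero at $t=0$ and at $t=\infty$. The second does so at $t=\infty$, and it depends only on $w(\a)$. By Rogers's identity (see \cite[\S1]{Rud15}) and the proof of \cite[Proposition~4]{Zag07} we have $\b(\a)-\rho(\a)=d\g$. Here the number of terms of $\g$ is bounded in terms of the number and the degrees of the $f$.

If $\a$ is a functional equation, then $\rho(\a)=0$, so $\g(0)-\g(\infty)$ is in $Z(k)$. Its class $s(\a)$ in $H$ does not depend on $\g$, by the statement for $k(t)$ in Lemma~\ref{Klemma}. The map $s$ is linear and vanishes on $\Q[k^*]$.

Let $\e=\sum_ic_i[f_i]$ be one of the given equations, and let $M$ be the $\Q$-vector space spanned by its arguments in the multiplicative group. After subtracting a complete specialisation, $\e$ is true by (b) and (c). Its symbol is then zero. So, as in the proof of Lemma~\ref{addlemma}, the tensor $\sum_ic_i(f_i)\otimes f_i\otimes f_i$ is the boundary of a fixed element of $C_5\otimes M\otimes M$. For an instance $\e(Q)$ over $k(t)$, the orders at $0$ and $\infty$ are linear forms on the subspace of $M$ spanned by the $f_i$ that are units at $Q$. Extend them to $M$, contract with them, and specialise to $Q$. This gives a $\g$ for $\e(Q)$ whose number of terms is bounded independently of $Q$. By our hypothesis, the image of $s$ is therefore in the span of the cycles with a bounded number of terms.

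Now take $\a_r=\Sigma(r\otimes(t))$ for a 5-tuple $r$ over $k$, with chain $\g_r$. The number of terms of $\g_r$ is bounded independently of $r$. We claim that $\rho(\a_r)(0)=\pm dr$, with a sign that is independent of $r$. Indeed, on the word $-v\otimes u\otimes u\otimes u$ the value of $\rho$ at $0$ is $u_0u_\infty\sum_{a,b}u_av_b(\infty,a,b,0)$. For $u$ supported on $\{0,1,\infty\}$ this equals $u_0u_1u_\infty\sum_bv_b\,(b)$. By the description of $L$ in the proof of Lemma~\ref{kleinlemma}, the value on the word of $L(\sigma x,\tau t)$ is then $\pm(\tau^{-1}\sigma x)$. So on the word of $I((x)\wedge(t))$ it is $\pm(x)$, and the claim follows from \eqref{gangl}.

For the right choice of sign, $\g_r(0)-\g_r(\infty)\pm r$ is therefore a cycle with a bounded number of terms. If $z=\sum_rn_rr$ is in $Z(k)$, then $\a=\sum_rn_r\a_r$ is a functional equation, and $s(\a)\pm z$ is a combination of these cycles. So the class of $z$ is in the span of the cycles with a bounded number of terms. As each $dh$ has six terms, this proves the proposition.
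\end{proof}

\end{document}
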